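\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem*{teo*}{Main Theorem}
\newtheorem*{crit}{Criterion for proper proximality}
\newtheorem{lm}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[teo]{Example}
\newtheorem{defi}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Av}{Av}
\newcommand{\E}{\mathbb{E}}

\keywords{Beckmann problem, unimodular random network, $p$-harmonic function, $\ell^p$-cohomology, properly proximal group}
\subjclass[2020]{31C20, 37A20, 20J06, 49Q22}

\title{Congested transport on random networks and proper proximality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On an infinite network, Beckmann's model of congested transport can be strictly cheaper than its Lagrangian counterpart. This happens exactly when there is a nonconstant $p$-harmonic function of finite energy. We show that, for every $1<p<\infty$, it almost surely does not happen on a hyperfinite unimodular random network, with no moment assumption on degrees or conductances. The same holds for invariant random networks on groups which are not properly proximal. We also prove that every countable group with nonzero first reduced $\ell^p$-cohomology is properly proximal, which answers a question of Osin, Toyosawa and Yang.
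\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Theoretical background}
This paper concerns three variational problems on infinite networks, and the information on graphs and groups that is obtained by comparing them. A \emph{network} $\Gamma$ is a connected, locally finite simple graph with a conductance $c(e)\in(0,\infty)$ on each edge. We fix $1<p<\infty$ and $q=p/(p-1)$. For a function $f$ on the vertices and a \emph{flow} $V$, i.e.\ an antisymmetric function on the oriented edges, we set
\[
\nabla f(x,y)=f(y)-f(x),\qquad \dive V(x)=\sum_{y\sim x}V(x,y),
\]
\[
\|\nabla f\|_p^p=\sum_e c(e)\,|\nabla f(e)|^p,\qquad \|V\|_q^q=\sum_e c(e)^{1-q}\,|V(e)|^q .
\]
Let $T=T_+-T_-$ be a finitely supported function on the vertices, with zero sum. The first problem is Beckmann's problem \cite{Be}
\begin{equation}\label{B}\tag{$\mathcal B$}
\mathcal B(T)=\min\big\{\|V\|_q\,:\,-\dive V=T\big\}.
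\end{equation}
The second is a problem of Kantorovich type,
\begin{equation}\label{K}\tag{$\mathcal K$}
\mathcal K(T)=\sup\big\{\langle T,f\rangle\,:\,\|\nabla f\|_p\le1\big\}.
\end{equation}
In the third, the unknown is a positive measure $Q$ on finite paths:
\begin{equation}\label{M}\tag{$\mathcal M$}
\mathcal M(T)=\inf\big\{\|i_Q\|_q\,:\,(e_0)_\#Q=T_-,\ (e_1)_\#Q=T_+\big\}.
\end{equation}
Here $e_0,e_1$ give the first and last vertex of a path, and the \emph{traffic intensity} $i_Q(e)$ is the $Q$-integral of the number of crossings of $e$.

On a finite network the three values coincide. Brasco and Petrache \cite{BP} proved the corresponding theorem on bounded Euclidean domains: convex duality links flows to potentials, and an optimal flow is acyclic, so that Smirnov's theorem \cite{Sm} decomposes it into paths. On an infinite network one only gets $\mathcal B\le\mathcal K=\mathcal M$, since a flow may send mass to infinity and recover it from another direction. We call $\Gamma$ \emph{gapless} if $\mathcal B(T)=\mathcal M(T)$ for all $T$. This is equivalent to the vanishing of the first reduced $\ell^p$-cohomology of $\Gamma$, and to the absence of nonconstant $p$-harmonic functions of finite energy (Proposition \ref{gapless}).

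For $p=2$, Cayley graphs of amenable groups are gapless by a theorem of Cheeger and Gromov \cite{CG}. This extends to hyperfinite unimodular random graphs, where it says that the free and wired spanning forests agree (see \cite{AL,Ga}). The proofs compute a trace or a von Neumann dimension, and these tools are not available for $p\ne2$. Gromov \cite[\S8]{Gr} asked about amenable groups and general $p$. In degree one, Tessera \cite{Te} treated groups with controlled F\o lner sequences, and Gournay \cite{Go1,Go2} used transport plans to treat the range $p\le2$ and Liouville groups. For graphs without symmetry, the results we know of need uniform geometric assumptions. Examples are volume doubling with a Poincar\'e inequality \cite{HS}, an isoperimetric inequality together with the Liouville property \cite{Go2}, or approximation by finite sphere packings \cite{BC}.

A second line of work concerns the \emph{properly proximal} groups of Boutonnet, Ioana and Peterson \cite{BIP}, whose definition is recalled in Section \ref{sec:pp}. Infinite amenable groups and inner amenable groups are not properly proximal. Ding \cite{Di} showed that exact groups with positive first $\ell^2$-Betti number are properly proximal. Osin, Toyosawa and Yang \cite[Section 5]{OTY} ask whether nonvanishing of the first reduced $\ell^p$-cohomology implies proper proximality. Their Theorem 1.6 gives a positive answer for finitely generated groups and $p=2$.

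\subsection{Goals of the paper}
We extend the theorem on hyperfinite random networks to every exponent, and we answer the question of \cite{OTY}. The definitions concerning random networks are in Appendix \ref{app}, and the three statements below are proved in Theorems \ref{hyper}, \ref{invariant} and \ref{groups}.

\begin{teo*}
Let $1<p<\infty$.
\begin{enumerate}
\item[(i)] Every hyperfinite unimodular random network is almost surely gapless.
\item[(ii)] Let $G$ be a countable group which is not properly proximal. Every random network with vertex set $G$, whose law is invariant under left translations, is almost surely gapless.
\item[(iii)] Every countable group $G$ with $\overline H{}^1(G,\ell^p(G))\neq0$ is properly proximal.
\end{enumerate}
\end{teo*}

Nothing is assumed on the degrees, the conductances, the growth or the isoperimetric profile. For instance, (i) applies to each cluster of any invariant percolation on $\mathbb Z^d$, with arbitrary stationary conductances. As noted in \cite{OTY}, statement (iii) is stronger than a positive answer to Gromov's question in degree one. We say nothing about higher degrees.

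The difficulty in (i) is the lack of homogeneity. A random network can contain long thin pieces and expanders at all scales, so it need not satisfy any Sobolev inequality or have controlled F\o lner sets. In our proof potentials are tested against flows, as in the convex duality used in \cite{BP}, and the traffic itself determines the geometry in which one works. If there is a gap, every vertex carries a potential and a circulation with nonzero pairing. We superpose the traffic of all these circulations, use it to measure cuts and volumes, and tile the network at every scale. Then one of two things happens. If tiles of consecutive scales overlap well, the potentials have a limit at infinity along large sets. If they do not, the overlaps form tilings with polynomially small boundary, on which we can sum by parts. In both cases the pairing vanishes.

Several ingredients have earlier sources. The splitting procedure of Lemma \ref{split} is the usual expander decomposition, see \cite{KVV}. Le Coz and Gournay \cite[Section 3]{LG} observed that isoperimetrically optimal sets are well connected inside, and Lemma \ref{stableiso} is a variant of this. Invariant changes of metric on unimodular graphs were used by Lee \cite{Le}. Turning a large cocycle into an almost equivariant probability measure is a known device, see \cite{BIP} and Ozawa's argument in \cite{CSU}.

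\subsection{Plan of the paper}
Section \ref{sec:beck} compares the three problems on a fixed network. In Section \ref{sec:meas} we introduce measured networks and prove a cut-off lemma. Section \ref{sec:tiles} contains the estimates on finite sets, which are combined in Section \ref{sec:hyper} to prove (i). Section \ref{sec:pp} treats (ii) and (iii). The Appendix translates random networks into measured ones and shows that the hypotheses cannot be dropped.

\section{Beckmann's problem on an infinite network}\label{sec:beck}

The material of this section is essentially known. We write $\langle\nabla f,V\rangle=\sum_e\nabla f(e)V(e)$, each unoriented edge being counted once. Then $|\langle\nabla f,V\rangle|\le\|\nabla f\|_p\|V\|_q$, and $\langle\nabla f,V\rangle=-\langle\dive V,f\rangle$ if $f$ or $V$ has finite support. Hence the Hahn--Banach theorem gives
\begin{equation}\label{dual}
\mathcal B(T)=\sup\big\{\langle T,f\rangle\,:\,f\text{ finitely supported},\ \|\nabla f\|_p\le1\big\}.
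\end{equation}

\begin{lm}\label{KM}
For every $T$ we have $\mathcal B(T)\le\mathcal K(T)=\mathcal M(T)$.
\end{lm}

\begin{proof}
The first inequality follows from \eqref{dual}. Summing $\nabla f$ along paths gives $\langle T,f\rangle\le\sum_e|\nabla f|\,i_Q$, so $\mathcal K\le\mathcal M$.

For the converse we follow the scheme of \cite{BP}. Exhaust $\Gamma$ by finite connected subnetworks $\Gamma_n$ containing the support of $T$, and let $V_n$ solve \eqref{B} on $\Gamma_n$. There is no oriented cycle along which $V_n>0$, since subtracting a small flow around it would lower the cost. Take a maximal oriented path along which $V_n>0$, and subtract the largest multiple of it which preserves signs. No flow enters its first vertex and none leaves its last one, so $T_-$ and $T_+$ decrease there by the subtracted amount. The support of the flow shrinks, and after finitely many steps we obtain an admissible $Q_n$ with $i_{Q_n}=|V_n|$.

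By \eqref{dual} on $\Gamma_n$, we have $\|V_n\|_q=\langle T,f_n\rangle$ for a function $f_n$ with energy at most $1$ on $\Gamma_n$, which we may take to vanish at a fixed vertex. A subsequence converges pointwise to some $f$ with $\|\nabla f\|_p\le1$. Thus $\mathcal M(T)\le\langle T,f\rangle\le\mathcal K(T)$.
\end{proof}

Let $D^p(\Gamma)=\{f:\|\nabla f\|_p<\infty\}$. We denote by $D^p_0(\Gamma)$ the space of those $f$ for which $\|\nabla(f-f_n)\|_p\to0$ for some finitely supported $f_n$. It contains the constants, and the quotient $D^p/D^p_0$ is the \emph{first reduced $\ell^p$-cohomology} of $\Gamma$. A \emph{circulation} is a flow $Z$ with $\dive Z=0$ and $\|Z\|_q<\infty$. A function $f$ is \emph{$p$-harmonic} if $\dive(c\,|\nabla f|^{p-2}\nabla f)=0$.

\begin{prop}\label{gapless}
The following are equivalent:
\begin{enumerate}
\item[(a)] $\Gamma$ is gapless;
\item[(b)] $\langle\nabla f,Z\rangle=0$ for every $f\in D^p(\Gamma)$ and every circulation $Z$;
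\item[(c)] every $p$-harmonic function in $D^p(\Gamma)$ is constant;
\item[(d)] $D^p(\Gamma)=D^p_0(\Gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume (a). Let $Z_n$ be the restrictions of $Z$ to finite sets of edges exhausting $\Gamma$, and let $T_n=-\dive Z_n$. The flow $Z_n-Z$ is admissible for $\mathcal B(T_n)$, and $\mathcal B(T_n)=\mathcal K(T_n)$ by Lemma \ref{KM}. Hence
\[
|\langle\nabla f,Z_n\rangle|=|\langle T_n,f\rangle|\le\|Z_n-Z\|_q\,\|\nabla f\|_p\to0,
\]
which is (b). To get (c) from (b), take $Z=c\,|\nabla f|^{p-2}\nabla f$.

Assume (c) and let $f\in D^p$. A pointwise limit of gradients is a gradient, so $\nabla D^p_0$ is a closed subspace of a reflexive space. Thus $\|\nabla(f-g)\|_p$ has a minimizer $g\in D^p_0$. The function $f-g$ is $p$-harmonic, hence constant, and (d) follows. Finally, (d) and \eqref{dual} give $\mathcal B=\mathcal K$, because $\langle T,f\rangle$ depends continuously on $\nabla f$.
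\end{proof}

\begin{oss}[Truncation]\label{trunc}
Functions in $D^p_0$ have zero pairing with every circulation. For $\eta>0$ and $f\in D^p$ we set
\[
f^{(\eta)}=\operatorname{sign}(f)\,(|f|-\eta)_+.
\]
Then $|\nabla f^{(\eta)}|\le|\nabla f|$ and $|\nabla(f-f^{(\eta)})|\le\min\{2\eta,|\nabla f|\}$. By dominated convergence, $\|\nabla(f-f^{(\eta)})\|_p\to0$ as $\eta\to0$. In particular, a function of $D^p$ which tends to $0$ at infinity belongs to $D^p_0$.
\end{oss}

\section{Measured networks}\label{sec:meas}

\begin{defi}
A \emph{measured network} is a locally finite Borel graph on a standard probability space $(X,\mu)$, with positive Borel conductances, which satisfies the \emph{mass transport principle}
\[
\int_X\sum_{y\in\Gamma_x}\Phi(x,y)\,d\mu(x)=\int_X\sum_{y\in\Gamma_x}\Phi(y,x)\,d\mu(x)\qquad\text{for all Borel }\Phi\ge0.
\]
Here $\Gamma_x$ is the connected component of $x$. The measured network is \emph{hyperfinite} if, outside a null set, the relation $y\in\Gamma_x$ is an increasing union of Borel equivalence relations $\mathcal R_n$ with finite classes.
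\end{defi}

The components meeting a null set form a null set, and we discard such components without further mention. A set is \emph{invariant} if it is a union of components. We denote by $B(x,R)$ the ball for the graph distance, and $e\subset A$ means that both endpoints of $e$ lie in $A$. For a Borel function $\varphi\ge0$ on the edges we set
\[
\E[\varphi]=\frac12\int_X\sum_{e\ni x}\varphi(e)\,d\mu(x).
\]
If $\varphi_x\ge0$ is a Borel family of functions on the edges of $\Gamma_x$, mass transport gives
\begin{equation}\label{mtp}
\E\Big[\sum_x\varphi_x\Big]=\int_X\sum_e\varphi_x(e)\,d\mu(x),
\end{equation}
where on the left $x$ runs over the component of the edge.

A \emph{packing} $\mathcal U$ is a Borel partition of a Borel set $\bigcup\mathcal U\subset X$ into finite sets, called \emph{tiles}, each contained in one component. We write $U(x)$ for the tile containing $x$. For a Borel function $\Phi\ge0$ on tiles, we define
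\[
\Av_{\mathcal U}\Phi=\int_{\bigcup\mathcal U}\frac{\Phi(U(x))}{\#U(x)}\,d\mu(x).
\]
By mass transport again,
\begin{equation}\label{av}
\Phi(U)=\sum_{y\in U}\psi(y)\qquad\Longrightarrow\qquad\Av_{\mathcal U}\Phi=\int_{\bigcup\mathcal U}\psi\,d\mu .
\end{equation}
Whenever we choose a partition of each tile, there are finitely many options. We make the choice Borel by means of a fixed Borel linear order on $X$.

\begin{lm}\label{select}
Suppose that it is not true that $\Gamma_x$ is gapless for a.e.\ $x$. After restricting to an invariant Borel set of positive measure and normalizing $\mu$, all components are infinite, and there are Borel families of functions $f_x$ and circulations $Z_x$ on $\Gamma_x$ such that
\begin{equation}\label{defect}
\|\nabla f_x\|_p\le1,\qquad\|Z_x\|_q\le1,\qquad\alpha(x):=\langle\nabla f_x,Z_x\rangle>0,\qquad x\in X.
\end{equation}
In particular $f_x\notin D^p_0(\Gamma_x)$ for every $x$.
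\end{lm}

\begin{proof}
Finite networks are gapless, so we remove the finite components. By the Lusin--Novikov theorem \cite[18.10]{Ke}, the vertices of $\Gamma_x$ can be enumerated in a way which is Borel in $x$. The triples $(x,f,Z)$ with $Z$ a circulation and satisfying \eqref{defect} then form a Borel subset of $X\times\mathbb R^{\mathbb N}\times\mathbb R^{\mathbb N\times\mathbb N}$. By Proposition \ref{gapless}, its projection on $X$ is the invariant set where $\Gamma_x$ is not gapless. This set is analytic, hence measurable, and it has positive measure. The Jankov--von Neumann theorem \cite[18.1]{Ke} gives a measurable section, which is Borel outside a null set.
\end{proof}

The next lemma is our criterion for membership in $D^p_0$. It does not use hyperfiniteness.

\begin{lm}[Cut-off]\label{cutoff}
Let $g_x$ be a Borel family of functions on $\Gamma_x$ with $\|\nabla g_x\|_p\le1$, and let $H\subset X$ be a Borel set. Assume one of the following:
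\begin{enumerate}
\item[(a)] $\sum_{x\in\Gamma_y}|g_x(y)|^p<\infty$ for a.e.\ $y\in H$;
\item[(b)] for a.e.\ $x$, the function $g_x$ vanishes at all but finitely many points of $H\cap\Gamma_x$.
\end{enumerate}
Then $g_x\in D^p_0(\Gamma_x)$ for a.e.\ $x$ such that $\Gamma_x$ meets $H$.
\end{lm}

\begin{proof}
We may suppose that every component meets $H$. Assume (a). Consider the vectors $\mathbf g(y)=(g_x(y))_{x\in\Gamma_y}$ and their unweighted norms
\[
S(y)=\|\mathbf g(y)\|_{\ell^p},\qquad L(e)=\|\mathbf g(y)-\mathbf g(y')\|_{\ell^p}\quad\text{for }e=\{y,y'\}.
\]
By \eqref{mtp} we have $\E[cL^p]\le1$. Thus $L$ is finite, and since $S$ is finite on $H$, it is finite everywhere.

Let $\chi_t$ be equal to $1$ on $[0,t]$, to $0$ on $[2t,\infty)$, and affine in between. Set $h^t_x(y)=\chi_t(S(y))\,g_x(y)$. By mass transport,
\[
\int_X\sum_y|h^t_x(y)|^p\,d\mu(x)=\int_X\big(\chi_t(S)\,S\big)^p\,d\mu\le(2t)^p,
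\]
so $h^t_x$ tends to $0$ at infinity for a.e.\ $x$. The map $v\mapsto\chi_t(\|v\|)v$ is $3$-Lipschitz on $\ell^p$, and it is the identity on the ball of radius $t$. By \eqref{mtp} and dominated convergence,
\[
\int_X\|\nabla(g_x-h^t_x)\|_p^p\,d\mu(x)\le4^p\,\E\big[cL^p\,1_{\{\max_eS>t\}}\big]\to0\qquad\text{as }t\to\infty.
\]
Remark \ref{trunc} gives $h^t_x\in D^p_0$ for a.e.\ $x$. Passing to an a.e.\ convergent sequence, we get $g_x\in D^p_0$.

Now assume (b). For $k\in\mathbb N$, replace $g_x$ by $0$ whenever $\sum_{y\in H}|g_x(y)|^p>k$. The new family satisfies $\int_HS^p\,d\mu\le k$ by mass transport, hence it satisfies (a). We conclude by letting $k\to\infty$.
\end{proof}

\section{Two kinds of well connected sets}\label{sec:tiles}

In this section $\Gamma$ is a fixed infinite network and $W$ is an arbitrary positive function on its edges. We define the \emph{width} of an edge and the \emph{mass} of a vertex by
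\begin{equation}\label{weights}
w(e)=c(e)^{1/p}\,W(e)^{1/q},\qquad m(y)=1+\sum_{e\ni y}W(e),
\end{equation}
and extend both additively to sets. We write $w(A,A')$ for the total width of the edges between $A$ and $A'$, and $\partial A$ for the set of edges with exactly one endpoint in $A$. The \emph{median} of $f$ on a finite set $U$ is the least $a$ such that $m(U\cap\{f>a\})\le m(U)/2$. It is a value of $f$ on $U$, and $m(U\cap\{f<a\})\le m(U)/2$ as well. From now on
\[
\varepsilon=\frac1{2p},\qquad\sigma=\frac\varepsilon2,
\]
and the constants $C,C_0,C_1$ depend on $p$ only.

\subsection{Cohesive sets}

\begin{defi}
Let $M\ge1$. A finite set $U$ is \emph{$M$-cohesive} if
\[
w(A,U\setminus A)\ge m(A)^{1-\varepsilon}\qquad\text{for all }A\subset U\text{ with }M\le m(A)\le m(U)/2.
\]
\end{defi}

\begin{lm}\label{split}
Every finite set $U$ has a partition into $M$-cohesive sets such that the edges joining different parts have total width at most $C\,M^{-\varepsilon}\,m(U)$.
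\end{lm}

\begin{proof}
As long as some part is not $M$-cohesive, split from it a set $A$ which violates the definition, and charge $m(y)\,m(A)^{-\varepsilon}$ to each $y\in A$. These charges cover the width of the new cut. For a given $y$, the masses of the successive sets $A$ for which $y$ is charged decrease at least by a factor $2$, and they are all at least $M$. Hence the total charge of $y$ is at most $m(y)\,M^{-\varepsilon}/(1-2^{-\varepsilon})$.
\end{proof}

\begin{lm}\label{conc}
Let $U$ be $M$-cohesive, let $\|\nabla f\|_p\le1$, and let $a$ be the median of $f$ on $U$. Then
\[
m\big(\{y\in U\,:\,|f(y)-a|>C_0\,M^{-\varepsilon}\}\big)<2M.
\]
\end{lm}

\begin{proof}
Let $A_t=U\cap\{f>t\}$. For $k\ge0$ consider the interval
\[
I_k=\{t\ge a\,:\,2^kM\le m(A_t)<2^{k+1}M\}.
\]
If it is not empty, let $A$ be the largest of the sets $A_t$ with $t\in I_k$. Cohesiveness, the coarea formula and H\"older's inequality give
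\[
|I_k|\,(2^kM)^{1-\varepsilon}\le\int_{I_k}w(A_t,U\setminus A_t)\,dt\le\sum_{e\cap A\ne\emptyset}w\,|\nabla f|\le\Big(\sum_{e\cap A\neq\emptyset}W\Big)^{1/q}\le(2^{k+1}M)^{1/q}.
\]
Since $1-\varepsilon-1/q=\varepsilon$, we obtain $|I_k|\le2\,(2^kM)^{-\varepsilon}$. Summing over $k$, we see that $m(A_t)<M$ for $t=a+C_0M^{-\varepsilon}$, where $C_0=3/(1-2^{-\varepsilon})$. The sublevel sets are treated in the same way.
\end{proof}

\subsection{Stable sets}

\begin{defi}
The \emph{cost} of a finite set $U$ is $\mathcal C(U)=w(\partial U)\,m(U)^\sigma$. A nonempty finite set $U$ is \emph{stable} if $\mathcal C(U)\le\mathcal C(A)+\mathcal C(U\setminus A)$ for all $A\subset U$.
\end{defi}

If a partition of a finite set has the least total cost, then all its parts are stable.

\begin{lm}\label{stableiso}
Let $U$ be stable and set $\delta=w(\partial U)/m(U)$. If $A\subset U$ and $m(A)\le m(U)/2$, then
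\[
w(\partial A\cap\partial U)+\delta\,m(A)\le\frac8\sigma\,w(A,U\setminus A).
\]
\end{lm}

\begin{proof}
Set $s=m(A)/m(U)$, $\beta=w(\partial A\cap\partial U)$, $\beta'=w(\partial U)-\beta$ and $\gamma=w(A,U\setminus A)$. Stability reads
\[
\beta+\beta'\le(\beta+\gamma)\,s^\sigma+(\beta'+\gamma)\,(1-s)^\sigma.
\]
By concavity, $(1-s)^\sigma\le1-\sigma s$ and $s^\sigma\le2^{-\sigma}\le1-\sigma/2$. Therefore
\[
2\gamma\ge\sigma\Big(\frac\beta2+\beta's\Big)\ge\frac\sigma4\big(\beta+(\beta+\beta')s\big),
\]
and $(\beta+\beta')s=\delta\,m(A)$.
\end{proof}

On a stable set, the pairing of a potential with a circulation is controlled by the traffic across the boundary.

\begin{prop}\label{flux}
Let $U$ be stable, let $\|\nabla f\|_p\le1$, and let $Z$ be a circulation. Then
\[
\Big|\sum_{e\subset U}\nabla f(e)\,Z(e)\Big|^q\le C\,\frac{m(U)}{w(\partial U)}\,\sum_{e\in\partial U}w(e)\,\frac{c(e)^{1-q}\,|Z(e)|^q}{W(e)}.
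\]
\end{prop}

\begin{proof}
Since $\Gamma$ is infinite and connected, $\delta=w(\partial U)/m(U)$ is positive. Let $a$ be the median of $f$ on $U$, and let $g$ be either $(f-a)_+$ or $(f-a)_-$. Set $N=\sum_{y\in U}m(y)\,g(y)^p$. For $e\in\partial U$, denote by $e_U$ its endpoint in $U$. We apply Lemma \ref{stableiso} to the sets $U\cap\{g^p>t\}$ and integrate over $t>0$. With H\"older's inequality and \eqref{weights}, this gives
\[
\sum_{e\in\partial U}w(e)\,g(e_U)^p+\delta N\le\frac8\sigma\sum_{e\subset U}w\,|\nabla(g^p)|\le\frac{8p}\sigma\sum_{e\subset U}w\,(\max_eg)^{p-1}\,|\nabla f|\le\frac{8p}\sigma\,N^{1/q}.
\]
It follows first that $N^{1/p}\le C/\delta$, and then that
\begin{equation}\label{trace}
\sum_{e\in\partial U}w(e)\,|f(e_U)-a|^p\le C\,\delta^{1-p}.
\end{equation}
Now multiply $\dive Z=0$ by $f-a$ and sum over $U$. If the boundary edges are oriented outwards, we get
\[
\sum_{e\subset U}\nabla f(e)\,Z(e)=\sum_{e\in\partial U}\big(f(e_U)-a\big)\,Z(e).
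\]
By H\"older's inequality and \eqref{trace}, the $q$-th power of the modulus of this sum is at most $C\,\delta^{-1}\sum_{\partial U}w^{1-q}|Z|^q$. It remains to note that $w^{-q}=c^{1-q}/W$.
\end{proof}

\section{Equivalence of the models in the hyperfinite case}\label{sec:hyper}

By Appendix \ref{app}, the following theorem contains part (i) of the Main Theorem.

\begin{teo}\label{hyper}
In a hyperfinite measured network, $\Gamma_x$ is gapless for a.e.\ $x$.
\end{teo}

\begin{proof}
We argue by contradiction and take $f_x$, $Z_x$ and $\alpha$ as in Lemma \ref{select}.

\vskip.2cm\noindent
\emph{Step 1: the weights.} For $R\in\mathbb N$, the congestion produced on an edge by distant vertices is
\[
\tau_R(e)=\sum_{x\,:\,e\not\subset B(x,R)}c(e)^{1-q}\,|Z_x(e)|^q.
\]
By \eqref{mtp} and dominated convergence, $\E[\tau_R]\to0$ as $R\to\infty$. We choose radii $R_k$ with $\E[\tau_{R_k}]\le4^{-k}$ and set
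\[
W(e)=\frac1{\deg y+\deg y'}+\sum_{k\ge1}2^k\,\tau_{R_k}(e),\qquad e=\{y,y'\}.
\]
Let $w$ and $m$ be given by \eqref{weights}. Then $0<W<\infty$ and
\begin{equation}\label{dominate}
\overline m:=\int_Xm\,d\mu<\infty,\qquad\tau_{R_k}\le2^{-k}\,W\quad\text{for all }k.
\end{equation}
We do not need $\E[w]$ to be finite.

\vskip.2cm\noindent
\emph{Step 2: a partition at each scale.} By hyperfiniteness and local finiteness, for each $j\ge1$ there is $n_j$ such that the set
\[
Y_j=\{y\,:\,y\text{ has a neighbour outside its }\mathcal R_{n_j}\text{-class}\}
\]
has measure at most $4^{-j}$. We split each $\mathcal R_{n_j}$-class into $2^j$-cohesive sets by Lemma \ref{split}. Let $P_j(y)$ be the part containing $y$, and let $F_j$ be the set of edges joining different parts \emph{of the same class}. Averaging the bound of Lemma \ref{split} by means of \eqref{av}, we get
\begin{equation}\label{cuts}
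\E[w\,1_{F_j}]\le C\,2^{-\varepsilon j}\,\overline m.
\end{equation}
These bounds are summable and $w>0$, so each edge lies in finitely many $F_j$. Likewise each vertex lies in finitely many $Y_j$. Consequently
\begin{equation}\label{merge}
y'\in\Gamma_y\qquad\Longrightarrow\qquad P_j(y)=P_j(y')\quad\text{for all large }j.
\end{equation}
We call $O_j(y)=P_j(y)\cap P_{j+1}(y)$ a \emph{cell of level $j$}, and we say that it is \emph{small} if $m(O_j(y))\le6\cdot2^j$. Let $X_0$ be the set of those $y$ for which $O_j(y)$ is small for only finitely many $j$. By \eqref{merge}, this set is invariant.

\vskip.2cm\noindent
\emph{Step 3: the set $X_0$ is null.} Let $x\in X_0$. For $y\in\Gamma_x$, let $a_{x,j}(y)$ be the median of $f_x$ on $P_j(y)$. The exceptional sets of Lemma \ref{conc} for $P_j(y)$ and $P_{j+1}(y)$ have total mass less than $6\cdot2^j$. If $O_j(y)$ is not small, it contains a vertex outside both of them, and so
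\[
|a_{x,j}(y)-a_{x,j+1}(y)|\le2\,C_0\,2^{-\varepsilon j}.
\]
Thus $a_{x,j}(y)$ converges as $j\to\infty$. By \eqref{merge} the limit $a_x$ does not depend on $y$, and it is a Borel function of $x$.

For $J,k\in\mathbb N$, let $H_{J,k}$ be the set of those $y\in X_0$ such that:
\begin{itemize}
\item no cell $O_j(y)$ with $j\ge J$ is small;
\item $P_J(y)\subset B(y,k)$, and $c(e)\ge1/k$ for all $e\subset B(y,k)$.
\end{itemize}
For $y\in H_{J,k}\cap\Gamma_x$ we have $|a_{x,J}(y)-a_x|\le C_12^{-\varepsilon J}$. Moreover $a_{x,J}(y)$ is a value of $f_x$ on $B(y,k)$, so
\[
|f_x(y)-a_x|\le C_1\,2^{-\varepsilon J}+k^{1+1/p}\max_{e\subset B(y,k)}c(e)^{1/p}\,|\nabla f_x(e)|.
\]
The last term tends to $0$ as $y$ leaves the finite subsets of $\Gamma_x$.

Fix $\eta>0$ and take any $J$ with $C_12^{-\varepsilon J}<\eta$. Then $(f_x-a_x)^{(\eta)}$ vanishes at all but finitely many points of $H_{J,k}\cap\Gamma_x$. By Lemma \ref{cutoff}(b), it belongs to $D^p_0(\Gamma_x)$ for a.e.\ $x\in H_{J,k}$. As $J$ and $k$ vary, these sets cover $X_0$. Letting $\eta\to0$ along a sequence and using Remark \ref{trunc}, we get $f_x\in D^p_0(\Gamma_x)$ for a.e.\ $x\in X_0$. By Lemma \ref{select}, this forces $\mu(X_0)=0$.

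\vskip.2cm\noindent
\emph{Step 4: cheap packings.} We claim that for each $n$ there is a packing $\mathcal U_n$ with stable tiles such that
\begin{equation}\label{cheap}
\mu\Big(X\setminus\bigcup\mathcal U_n\Big)\le2^{-n},\qquad\Av_{\mathcal U_n}\mathcal C\le2^{-n}.
\end{equation}
We call a cell of level $j$ \emph{admissible} if it is small and does not meet $Y_j\cup Y_{j+1}$. The boundary of such a cell is contained in $F_j\cup F_{j+1}$. Since $m\ge1$, a small cell has at most $6\cdot2^j$ vertices. By mass transport, the small cells of level $j$ which are not admissible cover a set of measure at most $12\cdot2^{-j}$. By Step 3 and the Borel--Cantelli lemma, a.e.\ $y$ lies in admissible cells of infinitely many levels.

Given $J$, choose $J'$ so that the admissible cells with level in $[J,J']$ cover a set of measure at least $1-2^{-n}$. For $y$ in this set, let $j(y)$ be the largest $j\in[J,J']$ for which $O_j(y)$ is admissible. The sets
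\[
U(y)=\{y'\in O_{j(y)}(y)\,:\,j(y')=j(y)\}
\]
form a packing $\mathcal U$. Let $e=\{y,y'\}$ be an edge with $y'\notin U(y)$, and set $j=j(y)$. If $y'\notin O_j(y)$, then $e\in F_j\cup F_{j+1}$. Otherwise $j(y')>j$, and then $y\notin O_{j(y')}(y')$ by the maximality of $j$. In both cases $e\in F_i$ for some $i\ge j$. Since $m(U(y))\le6\cdot2^j$, we obtain
\[
w(e)\,m(U(y))^\sigma\le6\sum_{i\ge J}2^{\sigma i}\,w(e)\,1_{F_i}(e).
\]
By \eqref{av} and \eqref{cuts}, it follows that
\[
\Av_{\mathcal U}\mathcal C\le12\sum_{i\ge J}2^{\sigma i}\,\E[w\,1_{F_i}]\le C\,\overline m\sum_{i\ge J}2^{-\sigma i}.
\]
This is at most $2^{-n}$ for $J$ large. We now replace each tile by a partition of it with the least total cost. This gives \eqref{cheap}.

\vskip.2cm\noindent
\emph{Step 5: conclusion.} Let $U_n(x)$ be the tile of $\mathcal U_n$ containing $x$. Since $w(\partial U)\le\mathcal C(U)$ and $w>0$, the bounds \eqref{cheap} show that each vertex is uncovered for only finitely many $n$, and each edge lies in the boundary of a tile for only finitely many $n$. Thus every ball centred at $x$ is contained in $U_n(x)$ for $n$ large. The series defining $\alpha(x)$ converges absolutely, hence
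\[
\alpha_n(x):=\sum_{e\subset U_n(x)}\nabla f_x(e)\,Z_x(e)\longrightarrow\alpha(x).
\]
Fix $k$, and let $X_{n,k}$ be the set of those $x\in\bigcup\mathcal U_n$ with $B(x,R_k)\subset U_n(x)$. If $U$ is a tile of $\mathcal U_n$ and $x\in U\cap X_{n,k}$, then no edge of $\partial U$ is contained in $B(x,R_k)$. Proposition \ref{flux} and \eqref{dominate} give
\[
\sum_{x\in U\cap X_{n,k}}|\alpha_n(x)|^q\le C\,\frac{m(U)}{w(\partial U)}\sum_{e\in\partial U}w(e)\,\frac{\tau_{R_k}(e)}{W(e)}\le C\,2^{-k}\,m(U).
\]
We average over the tiles by \eqref{av} and let $n\to\infty$. Fatou's lemma yields
\[
\int_X\alpha^q\,d\mu\le C\,2^{-k}\,\overline m.
\]
Since $k$ is arbitrary, this contradicts $\alpha>0$.
\end{proof}

\begin{oss}[Meaning of the weights]
If $W=c^{1-q}|Z|^q$ for a single flow $Z$, then $w=|Z|$. So the width of an edge is a traffic intensity, and the mass of a set is essentially its congestion cost. Step 1 superposes all the circulations $Z_x$ in this way, giving extra weight to long-range traffic.
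\end{oss}

\begin{coro}\label{amenable}
Let $G$ be a countable amenable group. Consider a random locally finite graph with positive conductances on the vertex set $G$, not necessarily connected, whose law is invariant under left translations. Then almost surely all its components are gapless.
\end{coro}

\begin{proof}
The orbit relation of a probability measure preserving action of $G$ is hyperfinite \cite{OW}, and so are its Borel subrelations. By Appendix \ref{app} and Theorem \ref{hyper}, the component of the identity is almost surely gapless. Invariance gives the same for the other vertices.
\end{proof}

\section{Proper proximality}\label{sec:pp}

Let $G$ be a countably infinite group. It is \emph{properly proximal} if it acts continuously on a compact space which has no invariant probability measure, but has a probability measure $\eta$ such that $gh\eta-g\eta\to0$ weakly as $g\to\infty$, for each $h\in G$. Left and right translations extend to commuting actions on the Stone--\v Cech boundary $\partial G=\beta G\setminus G$. We use the following result \cite[Theorem 4.3]{BIP}.

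\begin{crit}
The group $G$ is properly proximal if and only if there is no left-invariant state on the algebra of right-invariant elements of $C(\partial G)^{**}$.
\end{crit}

Bounded Borel functions on $\partial G$ define elements of $C(\partial G)^{**}$. Hence, if $G$ is not properly proximal, there is a left-invariant state on the right-invariant bounded Borel functions on $\partial G$.

In this section $\|\cdot\|$ is the norm of $\ell^p(G)$, $\mathbb B_R$ is its closed ball of radius $R$, and $\lambda_gv(k)=v(g^{-1}k)$. Let $G$ act on a standard probability space $(X,\mu)$, preserving $\mu$. A \emph{cocycle} is a Borel map $b:G\times X\to\ell^p(G)$ such that
\begin{equation}\label{cocycle}
b(gh,x)=b(g,x)+\lambda_g\,b(h,g^{-1}x).
\end{equation}

\begin{prop}\label{bounded}
Suppose that $G$ is neither amenable nor properly proximal, and let $b$ be a cocycle. Then there are $R<\infty$ and a Borel set $H$ with $\mu(H)>0$ such that
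\[
\|b(g,x)\|\le2R\qquad\text{for all }g\in G\text{ and a.e. }x\in H\cap gH.
\]
\end{prop}

\begin{proof}
The group acts on $\widehat X=X\times\ell^p(G)$ by
\[
g\cdot(x,v)=\big(gx,\ b(g,gx)+\lambda_gv\big).
\]
Let $\nu_g$ be the law of $(x,b(g,x))$ under $\mu$. By \eqref{cocycle} we have $\nu_{hg}=h_\#\nu_g$. For $v\ne0$ we consider the probability measure $\pi_v=|v|^p/\|v\|^p$ on $G$. It satisfies
\begin{equation}\label{mazur}
\pi_{\lambda_hv}(hA)=\pi_v(A),\qquad\|\pi_u-\pi_v\|_{\ell^1}\le4p\,\frac{\|u-v\|}{\|v\|}.
\end{equation}

\vskip.2cm\noindent
\emph{Step 1: two limits at each $\omega\in\partial G$.} The mass of $\nu_g$ which escapes in norm gives a finitely additive measure on $G$,
\[
\rho_\omega(A)=\lim_{R\to\infty}\,\lim_{g\to\omega}\int_{\{\|v\|>R\}}\pi_v(A)\,d\nu_g,\qquad A\subset G.
\]
As a function of $\omega$ this is a decreasing limit of continuous functions, so it is Borel.

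The remaining mass gives a measure on $\widehat X$. We call \emph{test function} a bounded Borel function $\Phi(x,v)$ which depends on finitely many coordinates of $v$ and is Lipschitz in them, uniformly in $x$. Test functions form a $G$-invariant algebra and vector lattice, which generates the Borel $\sigma$-algebra. In particular they determine finite measures and their order. The ball $\mathbb B_R$ is compact and metrizable for the weak topology. The positive measures on $X\times\mathbb B_R$ with first marginal at most $\mu$ form a weak-$*$ compact subset of the dual of $L^1(X;C(\mathbb B_R))$. Thus the restrictions of $\nu_g$ to $X\times\mathbb B_R$ have a limit as $g\to\omega$, and these limits increase with $R$. Their supremum is a measure $\nu_\omega$ with first marginal at most $\mu$, such that
\[
\int\Phi\,d\nu_\omega=\lim_{R\to\infty}\,\lim_{g\to\omega}\int_{\{\|v\|\le R\}}\Phi\,d\nu_g\qquad\text{for all test functions }\Phi\ge0.
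\]
By the monotone class theorem, $\omega\mapsto\nu_\omega(D)$ is Borel for each Borel set $D\subset\widehat X$. By construction,
\begin{equation}\label{total}
\nu_\omega(\widehat X)+\rho_\omega(G)=1.
\end{equation}

\vskip.2cm\noindent
\emph{Step 2: symmetries.} We claim that, for $h\in G$,
\begin{equation}\label{sym}
\rho_{\omega h}=\rho_\omega,\qquad\nu_{\omega h}=\nu_\omega,\qquad\rho_{h\omega}(hA)=\rho_\omega(A),\qquad\nu_{h\omega}=h_\#\nu_\omega.
\end{equation}
Given $\delta>0$, choose $r$ such that $\mu\{\|b(h,\cdot)\|>r\}<\delta$. For every $g$, \eqref{cocycle} shows that $\|b(gh,x)-b(g,x)\|\le r$ outside a set of measure $\delta$. Outside that set we have
\[
\{\|b(g,x)\|>R+r\}\subset\{\|b(gh,x)\|>R\}\subset\{\|b(g,x)\|>R-r\}.
\]
On the middle set, for $R>r$, the measures $\pi_{b(gh,x)}$ and $\pi_{b(g,x)}$ differ by at most $4pr/R$, by \eqref{mazur}. Letting $g\to\omega$, then $R\to\infty$ and finally $\delta\to0$, we get the first identity.

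For the second we use the complementary inclusions. The $k$-th coordinate of $b(gh,x)-b(g,x)$ has the same law as $b(h,x)(g^{-1}k)$, so it tends to $0$ in probability as $g\to\infty$. Hence the same is true of $\Phi(x,b(gh,x))-\Phi(x,b(g,x))$ for each test function $\Phi$, and the second identity follows.

For the last two identities we use $\nu_{hg}=h_\#\nu_g$. Outside a set of points $x$ of measure $\delta$, the second component of $h\cdot(x,v)$ is within distance $r$ of $\lambda_hv$. So the cut-off level $R$ again moves by at most $r$. We conclude as before, by \eqref{mazur} and by the invariance of the class of test functions.

\vskip.2cm\noindent
\emph{Step 3: an invariant measure.} Let $\phi$ be a left-invariant state on the right-invariant bounded Borel functions on $\partial G$. By \eqref{sym}, the formulas
\[
A\mapsto\phi\big(\omega\mapsto\rho_\omega(A)\big),\qquad\mathfrak m(D)=\phi\big(\omega\mapsto\nu_\omega(D)\big)
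\]
define invariant finitely additive measures on $G$ and on $\widehat X$. The first one vanishes, since $G$ is not amenable. Thus $\mathfrak m(\widehat X)=1$ by \eqref{total}. The first marginal of $\mathfrak m$ is at most $\mu$, so it equals $\mu$.

The argument for the third identity in \eqref{sym} shows that
\[
A\mapsto\lim_{R\to\infty}\int_{\{\|v\|>R\}}\pi_v(A)\,d\mathfrak m
\]
is also an invariant finitely additive measure on $G$. It vanishes too, and so there is $R$ with $\mathfrak m(X\times\mathbb B_R)>1/2$. The set function $A\mapsto\mathfrak m(A\times\mathbb B_R)$ on $X$ is dominated by $\mu$. It is therefore a measure, with a density $\theta$, and the set $H=\{\theta>1/2\}$ has positive measure.

Suppose that $\|b(g,x)\|>2R$ on a set $A\subset H\cap gH$ with $\mu(A)>0$. Then $A\times\mathbb B_R$ and $g\cdot(g^{-1}A\times\mathbb B_R)$ are disjoint subsets of $A\times\ell^p(G)$. Each has $\mathfrak m$-measure larger than $\mu(A)/2$, which is impossible.
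\end{proof}

We can now prove parts (ii) and (iii) of the Main Theorem. Both are trivial for finite groups.

\begin{teo}\label{invariant}
Suppose that $G$ is not properly proximal. Then every left-invariant random network with vertex set $G$ is almost surely gapless.
\end{teo}

\begin{proof}
By Corollary \ref{amenable} we may assume that $G$ is not amenable. As in Appendix \ref{app}, we pass to a measured network whose components are the orbits of a free measure preserving action of $G$. Suppose that the conclusion fails, and take $f_x$ as in Lemma \ref{select}.

Set $\mathbf f(y)=(f_x(y))_{x\in\Gamma_y}$. By \eqref{mtp}, the difference $\mathbf f(y)-\mathbf f(y')$ is in $\ell^p$ when $y\sim y'$, and hence whenever $y'\in\Gamma_y$. Therefore
\[
b(g,y)(k)=f_{k^{-1}y}(g^{-1}y)-f_{k^{-1}y}(y)
\]
defines a cocycle. Let $H$ and $R$ be given by Proposition \ref{bounded}. On a component $\Gamma$ which meets $H$, all the vectors $\mathbf f(y)$ lie in one coset of $\ell^p(\Gamma)$ in $\mathbb R^\Gamma$, and those with $y\in H$ form a set of diameter at most $2R$.

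By uniform convexity this set has a unique circumcentre $(a_x)_{x\in\Gamma}$ in the coset. The circumcentre is the limit of any minimizing sequence for the circumradius, and such a sequence can be chosen in a countable dense set. Thus $x\mapsto a_x$ is Borel. We have $\sum_x|f_x(y)-a_x|^p<\infty$ for $y\in H$. Lemma \ref{cutoff}(a) then gives $f_x\in D^p_0(\Gamma_x)$ for a.e.\ $x\in H$, in contradiction with Lemma \ref{select}.
\end{proof}

Recall that $\overline H{}^1(G,\ell^p(G))$ is the space of cocycles $b:G\to\ell^p(G)$, modulo the pointwise limits of the coboundaries $g\mapsto v-\lambda_gv$. If $G$ is finitely generated, it is isomorphic to the quotient $D^p/D^p_0$ of a Cayley graph with unit conductances, see \cite{MV}.

\begin{teo}\label{groups}
Let $G$ be a countable group. If $\overline H{}^1(G,\ell^p(G))\ne0$ for some $1<p<\infty$, then $G$ is properly proximal.
\end{teo}

\begin{proof}
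Suppose that $G$ is not properly proximal, and let $b$ be a cocycle. If $G$ is not amenable, Proposition \ref{bounded} with $X$ a single point shows that $b$ is bounded. The circumcentre $v$ of $b(G)$ is then fixed by the affine action, i.e.\ $b(g)=v-\lambda_gv$.

If $G$ is amenable, let $G_0$ be a finitely generated subgroup. Corollary \ref{amenable} and Proposition \ref{gapless} give $\overline H{}^1(G_0,\ell^p(G_0))=0$. As a $G_0$-module, $\ell^p(G)$ is an $\ell^p$-sum of copies of $\ell^p(G_0)$, and $b|_{G_0}$ is the pointwise limit of its projections on finitely many summands. So $b|_{G_0}$ is a pointwise limit of coboundaries. Since $G_0$ is arbitrary, the same is true of $b$.
\end{proof}

\appendix
\section{Unimodular random networks}\label{app}

\subsection{Definitions and links to measured networks}
We follow \cite{AL,AHNR}. A random rooted network $(\Gamma,o)$, possibly with marks, is \emph{unimodular} if $\sum_y\Phi(\Gamma,o,y)$ and $\sum_y\Phi(\Gamma,y,o)$ have the same expectation for every isomorphism-invariant Borel function $\Phi\ge0$. It is \emph{hyperfinite} if it can be marked, preserving unimodularity, with an increasing sequence of subgraphs which have finite components and exhaust $\Gamma$.

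Given such a marking, add independent uniform labels to the vertices. Let $\mu$ be the resulting law on the space $X$ of isomorphism classes of rooted marked networks with distinct labels. Join two points of $X$ if one is obtained from the other by moving the root along an edge, and give the new edge the same conductance. Since the labels are distinct, $\Gamma_x$ is isomorphic to the network underlying $x$. Unimodularity is the mass transport principle, and the marked subgraphs define the relations $\mathcal R_n$. We thus obtain a hyperfinite measured network.

Now consider a left-invariant random locally finite graph with conductances on an infinite countable group $G$. Let $X$ be the product of its sample space with $[0,1]^G$. The diagonal action of $G$ preserves the measure and is free outside a null set. Join $x$ to $g^{-1}x$, with the same conductance, whenever the identity and $g$ are adjacent in the sample $x$. This is a measured network, and $g\mapsto g^{-1}x$ is an isomorphism from the sample onto the graph induced on the orbit of $x$.

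\subsection{The role of the hypotheses}

\begin{exa}\label{tree}
A regular tree of degree at least $3$, with unit conductances, is not gapless for any $1<p<\infty$. Indeed, let $f$ be the indicator function of one side of an edge. Let $Z$ carry unit mass across this edge and split equally at each branching, on both sides. Then $Z$ is a circulation and $|\langle\nabla f,Z\rangle|=1$.
\end{exa}

\begin{exa}
Hyperfiniteness cannot be weakened to the existence of F\o lner sets. Replace the edges of the tree by paths with independent, identically distributed, unbounded lengths of finite mean. With a suitable choice of the root, this is a unimodular random graph. It contains arbitrarily long unbranched paths, so its Cheeger constant is $0$. The flow of Example \ref{tree} has finite expected cost, so the graph is almost surely not gapless.
\end{exa}

\begin{exa}
In contrast with Corollary \ref{amenable}, connectedness is needed in Theorem \ref{invariant}. The group $\mathbb F_2\times\mathbb Z$ is inner amenable, hence not properly proximal \cite{BIP}. The edges given by the generators of $\mathbb F_2$ form an invariant graph whose components are $4$-regular trees.
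\end{exa}

\end{document}
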